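# Nekhoroshev stability with $n-2$ in the exponent, for smooth, Gevrey and analytic Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an $\varepsilon$-perturbation of a convex or quasi-convex integrable Hamiltonian with $n\ge3$ degrees of freedom. Let $C\sqrt\varepsilon\le\rho\le1$ and $K=(\rho/\sqrt\varepsilon)^{1/(n-2)}$. We prove that a drift $\rho$ of the actions takes time at least $c\,\varepsilon^{-1/2}K^{\ell-1}$ in class $C^\ell$, $\ell\ge n+3$, and at least $c\,\varepsilon^{-1/2}\exp(cK^{1/\alpha})$ in the Gevrey class of order $\alpha\ge1$. For fixed $\rho$, the second bound has exactly the exponent $1/(2\alpha(n-2))$ of the known examples of Arnold diffusion. We construct examples showing that the first bound is optimal up to $2n-3$ derivatives.

## 1. Introduction

Let $\mathbb T^n=\mathbb R^n/\mathbb Z^n$, $n\ge3$, and let $\mathcal D\subset\mathbb R^n$ be open and convex. We study
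$$H(p,q)=h(p)+f(p,q),\qquad (p,q)\in\mathcal D\times\mathbb T^n,$$
where $h$ is convex or quasi-convex and $f$ has size $\varepsilon$.

### Known results

For smooth or finitely differentiable $f$, one has $|p(t)-p(0)|\lesssim\varepsilon^b$ for $|t|\lesssim\varepsilon^{-M}$.

- Bambusi and Langella [BL] obtain every $b<1/2$ and every $M$, for $h=|p|^2/2$ and $f=\varepsilon V$ with $V\in C^\infty$.
- In class $C^\ell$, Bounemoura [Bo] obtains $b=\frac1{2n}$ and $M=\frac{\ell-2}{2n}$. He remarks that the method of [BM] gives any $M<\frac{\ell-2}{2(n-1)}$.
- Barbieri, Marco and Massetti [BMM] obtain $b=\frac1{2n}$ and $M=\frac12+\frac{\ell-1}{2n}$, up to a logarithmic loss, for real $\ell\ge n+1$. They also treat steep $h$.

For Gevrey-$\alpha$ Hamiltonians, where $\alpha=1$ is the analytic case, the time is $\exp(c\,\varepsilon^{-a})$.

- The value $a=\frac1{2\alpha n}$ is due to Lochak–Neishtadt and Pöschel [Lo, LN, Pö] for $\alpha=1$, and to Marco–Sauzin [MS] in general.
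- Bounemoura and Marco [BM] obtain $a=\frac1{2\alpha(n-1)}$ for a fixed confinement radius.
- For $\alpha=1$, J. Zhang and K. Zhang [ZZ] obtain $a=\frac{1-8b}{2(n-2)}$ with radius $\varepsilon^b$, for $0<b<\frac1{2n+4}$.
- There are examples with a drift of order one in time $\exp(C\varepsilon^{-1/(2\alpha(n-2))})$. They are due to Bessi [Be] and K. Zhang [Z] for $\alpha=1$, and to Herman, Marco and Sauzin [MS] for $\alpha>1$.

### New results

Write $\|D^mF\|$ for the supremum of the operator norm of the $m$-th derivative. The norm $\|F\|_{C^s}$ is $\sum_{m\le s}\|D^mF\|$, plus the top Hölder seminorm if $s\notin\mathbb N$. Put
$$\|F\|_{G^\alpha_\lambda}=\sum_{m\ge0}\frac{\lambda^m}{m!^\alpha}\|D^mF\|.$$
Fix $A\ge1$. We consider two regularity assumptions.

**(H)** $\ell\ge n+3$ is real, $\|f\|_{C^\ell}\le\varepsilon$, and $\|D^2h\|_{C^{\lfloor\ell\rfloor+2}}\le A$.

**(G)** $\alpha\ge1$, $0<\lambda_0\le1$, $\|f\|_{G^\alpha_{\lambda_0}}\le\varepsilon$, and $\|D^2h\|_{G^\alpha_{\lambda_0}}\le A$.

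We call $h$ *convex* if $D^2h\ge A^{-1}$. We call it *quasi-convex* if $|h|+|\nabla h|\le A$ and $D^2h+A\,\nabla h\otimes\nabla h\ge A^{-1}$. On a compact domain, the usual definition of quasi-convexity implies this for large $A$.

**Theorem 1.** *Let $h$ be convex or quasi-convex, and assume (H) or (G). There are $C,c>0$, depending only on $n$, $A$ and on $\ell$ or $(\alpha,\lambda_0)$, with the following property. If $C\sqrt\varepsilon\le\rho\le1$ and $B(p(0),2\rho)\subset\mathcal D$, then $|p(t)-p(0)|\le\rho$ for*
$$|t|\le\frac c{\sqrt\varepsilon}\Big(\frac\rho{\sqrt\varepsilon}\Big)^{\frac{\ell-1}{n-2}}\quad\text{in case (H)},\qquad
|t|\le\frac c{\sqrt\varepsilon}\exp\Big(c\Big(\frac\rho{\sqrt\varepsilon}\Big)^{\frac1{\alpha(n-2)}}\Big)\quad\text{in case (G)}.$$

For $\rho=\varepsilon^b$ with any $0\le b<1/2$, this gives
$$M=\frac12+\frac{(1-2b)(\ell-1)}{2(n-2)},\qquad a=\frac{1-2b}{2\alpha(n-2)}.$$
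These exceed the exponents of [Bo, BMM, BM, ZZ] at the same radius. For fixed $\rho$ in case (G) we reach the endpoint $a=\frac1{2\alpha(n-2)}$. By the examples above, it is optimal for every $\alpha\ge1$.

In finite smoothness we prove the following converse.

**Theorem 2.** *Let $n\ge3$ and $\ell\ge2$. There is $C$ such that, whenever $\rho\ge C\sqrt\varepsilon$, there exist $V\in C^\infty(\mathbb T^n)$ with $\|V\|_{C^\ell}\le1$ and an orbit of $\frac12|p|^2+\varepsilon V(q)$ with $|p(t)-p(0)|>\rho$ for some*
$$0<t\le\frac C{\sqrt\varepsilon}\Big(\frac\rho{\sqrt\varepsilon}\Big)^{\frac{\ell+2n-4}{n-2}}\log\frac\rho{\sqrt\varepsilon}.$$

Consider the setting of [BL], namely $H=\frac12|p|^2+\varepsilon V(p,q)$ on $\mathbb R^n\times\mathbb T^n$. Let $M_*(b,\ell)$ be the supremum of the $M$ such that, for small $\varepsilon$, all orbits for all $\|V\|_{C^\ell}\le1$ satisfy $|p(t)-p(0)|\le\varepsilon^b$ for $|t|\le\varepsilon^{-M}$. The two theorems give at once:

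**Corollary.** *For $0\le b<\frac12$ and $\ell\ge n+3$,*
$$\frac12+\Big(\frac12-b\Big)\frac{\ell-1}{n-2}\ \le\ M_*(b,\ell)\ \le\ \frac12+\Big(\frac12-b\Big)\frac{\ell+2n-4}{n-2}.$$
*Moreover, if $M>\frac12$, no bound $|p(t)-p(0)|\le C\sqrt\varepsilon$ for $|t|\le\varepsilon^{-M}$ holds uniformly on the unit ball of any $C^\ell$.*

Thus the growth rate of $M_*$ in $\ell$ is determined. We do not determine its exact value, and we do not treat general steep $h$.

### Method

Stability is better near resonances (Lochak [Lo]), and a drifting orbit must cross resonances [BM]. Zhang and Zhang [ZZ] use one non-resonant normal form to force the orbit near a double resonance. The order of that resonance grows as $\varepsilon\to0$, which causes their loss.

We use an induction on scales instead. If an orbit meets two resonances of order at most $N$ but no double resonance, then it crosses a gap between two resonant zones. In the gap we reduce the perturbation by a normal form. There the orbit also meets two new resonances of order at most $3N$, so the argument repeats. When a double resonance appears, the reduction of the perturbation pays for its order.

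Below, $C$ and $c$ denote positive constants that depend only on the fixed parameters.

## 2. Local norms

Let $U_\lambda=B(0,\lambda)\times\mathbb R^n$, with coordinates $(y,\theta)$ and $\frac12\le\lambda\le5$.

- In case (H), $|F|_\lambda$ is the $C^\ell(U_\lambda)$ norm and $|F|^+_\lambda$ is the $C^{\lfloor\ell\rfloor+2}(U_\lambda)$ norm.
- In case (G), both are the $G^\alpha_\lambda(U_\lambda)$ norm.

For $0<\delta\le1$ we use the following facts.

**(N1)** Both norms are invariant under translations in $\theta$ and satisfy $|FG|\le C|F||G|$.

**(N2)** $|DF|_{\lambda-\delta}\le C\delta^{-\alpha}|F|_\lambda^+$. In case (H), omit the factor $\delta^{-\alpha}$.

**(N3)** If a vector field satisfies $|X|_\lambda\le\delta$, then its flow $\Phi^t$, $|t|\le1$, maps $U_{\lambda-\delta}$ into $U_\lambda$, and $|F\circ\Phi^t|_{\lambda-\delta}\le C|F|_\lambda$.

In case (H) these are standard, and (N1), (N3) hold for every $C^s$ with $s\ge1$.

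In case (G), (N1) is Leibniz's rule, and (N2) follows from $(m+1)^\alpha(1-\delta/\lambda)^m\le C\delta^{-\alpha}$. For (N3), combine Faà di Bruno's formula with the inequality $k!\,m_1!\cdots m_k!\le(m_1+\dots+m_k)!$, valid for $m_i\ge1$. This gives
$$|F\circ\Phi|_{\lambda-\delta}\le\sum_k\frac{\|D^kF\|}{k!^\alpha}\Big(\sum_{m\ge1}\frac{(\lambda-\delta)^m}{m!^\alpha}\|D^m\Phi\|\Big)^k\le|F|_\lambda$$
whenever $|\Phi-\mathrm{id}|_{\lambda-\delta}\le\delta$. Hence the Picard iterates of the flow all satisfy this last condition, and so does their limit.

Our sign convention is $\frac d{dt}F\circ\Phi^t=\{F,\chi\}\circ\Phi^t$ for the Hamiltonian flow of $\chi$. If $\{H_0,\chi\}=-u$, then differentiating $(H_0+g+tu)\circ\Phi^t$ in $t$ gives
$$(H_0+g+u)\circ\Phi^1=H_0+g+\int_0^1\{g+tu,\chi\}\circ\Phi^t\,dt.\tag{1}$$

**Definition.** The Hamiltonian $h+f$ has *type $(A',\eta,r,N)$ at $p$* if it is defined on $B(p,r)\times\mathbb T^n$, satisfies $D^2h\ge1/A'$ there, and
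$$|(D^2h)(p+ry)|_1^+\le A',\qquad |f(p+ry,\theta/N)|_1\le\eta r^2 .$$
Along orbits in this domain, $|\dot p|\le\eta r^2N$.

## 3. Two normal form lemmas

The first lemma is a scaled version of periodic averaging and confinement [Ne, Lo, MS, Bo]. We include the proof because the exact scaling matters. Put
$$W(K)=K^{\ell-1}\ \text{ in case (H)},\qquad W(K)=\exp(c_0K^{1/\alpha})\ \text{ in case (G)}.$$

**Lemma 1.** *There are $c_0,c_1,c\in(0,1)$ with the following property. Let $h+f$ have type $(2A,\eta,r,N)$ at $p_0$, with $\eta\le c_1$. Suppose that $T>0$, $T\omega_*\in\mathbb Z^n$ and $|\nabla h(p_0)-\omega_*|\le c_1r$. Then every orbit with $p(t_0)=p_0$ stays in $B(p_0,r/4)$ for*
$$|t-t_0|\le\frac c{\eta rN}\,W\Big(\frac1{TrN}\Big).$$

*Proof.* Put $K=1/(TrN)$, $p=p_0+ry$, $q=\theta/N$, and use $rNt$ as time. Up to an additive constant, the Hamiltonian becomes
$$r^{-2}H=\Lambda+Q(y)+F(y,\theta),\qquad \Lambda=\omega_*\cdot y/r,$$
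with
$$|F|_1\le\eta,\qquad |Q|_1^+\le C,\qquad Q(0)=0,\qquad Q(y)\ge\frac{|y|^2}{4A}-c_1|y|.$$
The flow $\phi^t$ of $\Lambda$ consists of translations of $\theta\in\mathbb R^n/N\mathbb Z^n$ and has period $1/K$.

We must show that reaching $|y|=1/4$ from $y=0$ takes time at least $cW(K)/\eta$. For bounded $K$ this follows from $|\dot y|\le\eta$. So assume that $K$ is large.

*The averaging step.* Given $\Lambda+Z+P$ with $\{Z,\Lambda\}=0$, put
$$\bar P=K\int_0^{1/K}P\circ\phi^t\,dt,\qquad \chi=K\int_0^{1/K}t\,(P-\bar P)\circ\phi^t\,dt .$$
Then $\{\bar P,\Lambda\}=0$ and $\{\Lambda,\chi\}=-(P-\bar P)$. In every seminorm invariant under translations of $\theta$, the size of $\chi$ is at most $K^{-1}$ times that of $P$. By (1), the time-one map of $\chi$ transforms the Hamiltonian into $\Lambda+(Z+\bar P)+P_+$, where
$$P_+=\int_0^1\{Z+\bar P+t(P-\bar P),\chi\}\circ\Phi^t\,dt .$$
We iterate this step, starting from $Z=Q$ and $P=F$.

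*Case (G).* Let $m=\lfloor c'K^{1/\alpha}\rfloor$, $\delta=1/(8m)$ and $\lambda_i'=\frac34-2i\delta$. We claim that after $i\le m$ steps
$$|P|_{\lambda'_i}+|DP|_{\lambda'_i}\le e_i:=C\eta\,2^{-i}.$$
For $i=0$ this is (N2). Suppose it holds up to $i$. Then $|DZ|_{\lambda'_i}\le C$ and $|D\chi|_{\lambda'_i}\le e_i/K\le\delta$. By (N1) and (N3), $|P_+|_{\lambda'_i-\delta}\le Ce_i/K$. By (N2),
$$|P_+|_{\lambda'_{i+1}}+|DP_+|_{\lambda'_{i+1}}\le Cm^\alpha e_i/K\le e_i/2$$
if $c'$ is small. This proves the claim. Take $c_0=c'\log2$.

*Case (H).* If $Z$ and $P$ are bounded in $C^s$ with $s\ge2$, then $\|P_+\|_{C^{s-1}}\le CK^{-1}\|P\|_{C^s}$ on a slightly smaller domain. Let $\beta=\ell-\lfloor\ell\rfloor$. After $\lfloor\ell\rfloor-1$ steps,
$$\|Z\|_{C^2}\le C,\qquad \|P\|_{C^{1+\beta}}\le C\eta K^{1-\lfloor\ell\rfloor}.$$
If $\beta>0$, mollify at scale $1/K$ to write $P=P'+P''$ with $\|P'\|_{C^2}\le C\eta K^{2-\ell}$ and $\|P''\|_{C^1}\le C\eta K^{1-\ell}$. Apply one more step to $\Lambda+Z+P'$, and add $P''\circ\Phi^1$ to the remainder.

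*Conclusion.* In both cases we obtain on $U_{1/2}$ a Hamiltonian $\Lambda+Z+P$ with
$$\{Z,\Lambda\}=0,\qquad\|Z-Q\|_{C^1}\le C\eta,\qquad\|P\|_{C^1}\le C\eta/W(K).$$
The flows used move points by at most $C\eta$ in total. So an orbit segment in $|y|\le1/4$ pulls back to an orbit in $U_{1/2}$. Along it, $|\dot Z|=|\{Z,P\}|\le C\eta/W(K)$.

If the original segment joins $y=0$ to $|y|=1/4$, then $Z$ changes by at least $\frac1{64A}-\frac{c_1}4-C\eta$. This is at least $\frac1{128A}$ if $c_1$ is small, and the lemma follows. ∎

We now fix the exponent
$$\tau=\frac{n\ell-2}{n+\ell-3}\ \text{ in case (H)},\qquad \tau=n\ \text{ in case (G)}.$$
In case (G) we also set $\ell=2n+1$. In both cases
$$2\le\tau<\ell/2.\tag{2}$$
Indeed, in case (H) these inequalities read $(n-2)(\ell-2)\ge0$ and $\ell^2-(n+3)\ell+4>0$. Moreover
$$x^{\tau-1}\,W\big(Kx^{-\frac{n-\tau}{n-2}}\big)\ge W(K)\qquad(x\ge1,\ K>0).\tag{3}$$
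This is obvious in case (G). In case (H) it is an equality, since $(\tau-1)(n-2)=(\ell-1)(n-\tau)$.

**Lemma 2.** *For every sufficiently large $L$ there are $\eta_L,C_L>0$ with the following property. Put $r'=L^{-\tau}r$ and $N'=LN$. Let $(p(t),q(t))$, $t\in I$, be an orbit of $h+f$. Assume that $h+f$ has type $(A',\eta,r,N)$ at every $p(t)$, with $1\le A'\le2A$ and $\eta\le\eta_L$, and that*
$$|k\cdot\nabla h(p(t))|\ge rN\qquad(t\in I,\ k\in\mathbb Z^n,\ 0<|k|\le N').$$
*Then there is a Hamiltonian $h'+f'$ with an orbit $(p'(t),q'(t))$, $t\in I$, such that $h'+f'$ has type $(A'+C_L\eta,\ \eta/2,\ r',N')$ at every $p'(t)$, and*
$$|\nabla h'(p'(t))-\nabla h(p(t))|\le r'.$$

*Proof.* In this proof $C$ is independent of $L$. Around each point $p_0$ of $p(I)$ we use the coordinates $p=p_0+r'y$, $q=\theta/N'$, and all norms refer to these coordinates. Compared with the coordinates defining the given type, derivatives of order $m$ gain a factor $L^{-m}$. The top Hölder seminorm gains $L^{-\ell}$.

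*Smoothing.* Let $S$ be convolution in $(y,\theta)$ with a real kernel $\psi(y)\varphi(\theta)$, chosen as follows. The function $\psi\in C_c^\infty(B(0,1))$ has integral $1$ and vanishing moments of orders $1,\dots,\lfloor\ell\rfloor$. The Fourier transform $\hat\varphi\in C_c^\infty(B(0,1))$ equals $1$ near $0$. As an operator in $(p,q)$, $S$ does not depend on $p_0$. We claim that
$$|(1-S)f|_4\le CL^{-\ell}\eta r^2,\qquad |Sf|_4^++|D^2Sf|_4^+\le C\eta r^2.\tag{4}$$
The second bound follows from $|f|_5\le\eta r^2$ by putting the extra derivatives on the kernel. The first follows in case (H) from Taylor's formula and the vanishing moments. In case (G), the same argument gives
$$\|D^m(1-S)f\|_{U_4}\le C\|D^{m+\ell}f\|_{U_5}\le CL^{-m-\ell}(m+\ell)!^\alpha\eta r^2 .$$
Multiply by $4^m/m!^\alpha$ and sum over $m$, with $L\ge8$.

*The cohomological equation.* Let $g(p)$ be the average of $Sf$ over the angles, and let $u=Sf-g$. Then $u$ belongs to the Banach space $E$ of functions
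$$\sum_{0<|k|\le N'}u_k(y)e^{2\pi ik\cdot\theta/N'}$$
with norm $|\cdot|_4^+$. On $E$, write $\nabla h(p)\cdot\partial_q=\mathcal L_0+\mathcal L_1$, where
$$\mathcal L_0=N'\nabla h(p_0)\cdot\partial_\theta,\qquad \mathcal L_1=N'\big(\nabla h(p_0+r'y)-\nabla h(p_0)\big)\cdot\partial_\theta .$$

We invert $\mathcal L_0$ as in Bohr's inequality. Fix $w\in L^1(\mathbb R)$ with $\int w(t)e^{2\pi i\xi t}dt=1/(2\pi i\xi)$ for $|\xi|\ge1$. Such a $w$ exists because Fourier transforms of $H^1(\mathbb R)$ functions are integrable. By the non-resonance assumption,
$$\mathcal L_0^{-1}v(y,\theta)=\int w(rNt)\,v\big(y,\theta+tN'\nabla h(p_0)\big)\,dt\qquad(v\in E).$$
Hence $\|\mathcal L_0^{-1}\|\le C/(rN)$.

On $E$, the operator $\partial_\theta$ is convolution with a fixed Schwartz function. Also $|\nabla h(p_0+r'y)-\nabla h(p_0)|_4^+\le Cr'$. So $\|\mathcal L_1\|\le CN'r'=CL^{1-\tau}rN$. For large $L$, a Neumann series gives $\chi\in E$ with
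$$\nabla h\cdot\partial_q\chi=u,\qquad|\chi|_4^+\le C\eta r/N.$$
The Fourier coefficients of $\chi$ are $u_k/(2\pi i\,k\cdot\nabla h)$, and the denominators do not vanish. Thus the local solutions agree. They define one real function on $\bigcup_{t\in I}B(p(t),4r')\times\mathbb T^n$.

*The transformation.* In the coordinates $(y,\theta)$, Poisson brackets and Hamiltonian vector fields carry the factor $N'/r'$. So $|X_\chi|_3\le C_L\eta\le1$. Let $\Phi^s$ be the flow of $\chi$. By (1), $(h+f)\circ\Phi^1=h'+f'$, where
$$h'=h+g,\qquad f'=((1-S)f)\circ\Phi^1+\int_0^1\{g+su,\chi\}\circ\Phi^s\,ds .$$
By (4) and (N1)–(N3),
$$|f'|_2\le\big(CL^{2\tau-\ell}+C_L\eta\big)\,\eta\,r'^2 .$$
By (2), this is at most $\eta r'^2/2$ if $L$ is large and then $\eta_L$ is small.

Put $(p'(t),q'(t))=\Phi^{-1}(p(t),q(t))$. Then $|p'(t)-p(t)|\le C_L\eta r'\le r'$, so $B(p'(t),r')\subset B(p(t),2r')$. Finally, (4) gives $|\nabla_pg|\le C_L\eta r'$ and $|D_p^2g|_2^+\le C_L\eta$. For small $\eta_L$, these bounds give the stated type and the bound on the change of frequency. ∎

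## 4. Periodic approximation near a double resonance

**Lemma 3.** *There is $C_n$ with the following property. Let $X\in\mathbb R^{n-1}$ and $\beta>0$. Let $k_1',k_2'\in\mathbb Z^{n-1}$ be linearly independent, with $|k_i'|\le N$ and $\operatorname{dist}(k_i'\cdot X,\mathbb Z)\le\beta$. If*
$$\sigma:=(C_nN\beta)^{1/(n-2)}<1,$$
*then there is an integer $m$ with $1\le m\le N\sigma/\beta$ and $\operatorname{dist}(mX,\mathbb Z^{n-1})\le\sigma$.*

*Proof.* In $\mathbb T^{n-1}$, consider the balls of radius $\sigma/2$ centred at $mX$, for integers $0\le m\le N\sigma/\beta$. The sum of their volumes exceeds $v_nN\sigma^n/\beta=v_nC_nN^2\sigma^2$, where $v_n>0$ depends only on $n$.

On these balls, $k_1'\cdot x$ and $k_2'\cdot x$ are both within $2N\sigma$ of an integer. The map $x\mapsto(k_1'\cdot x,k_2'\cdot x)$ is a surjective homomorphism onto $\mathbb T^2$, so it preserves Haar measure. The union of the balls therefore has volume at most $16N^2\sigma^2$.

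With $C_n=16/v_n$, two of the balls meet. Take for $m$ the difference of their indices. ∎

## 5. Proof of Theorem 1

**Reduction to the convex case.** If $h$ is quasi-convex, replace $H$ by
$$e^{AH}=e^{Ah}+e^{Ah}(e^{Af}-1).$$
The first term has Hessian $Ae^{Ah}(D^2h+A\nabla h\otimes\nabla h)$, so it is convex with a new constant. It satisfies the regularity assumption, and the second term has norm at most $C\varepsilon$. The orbits are unchanged, and time is rescaled on each of them by a constant bounded above and below. So we assume that $h$ is convex.

**Parameters.** Fix $L\ge4A$ so large that Lemma 2 applies and $4L^{-\tau}\le c_1$. Then fix $\eta\le\min(c_1,\eta_L,A/(2C_L))$. From now on, constants may depend on these choices. Let $N_0=1$ in case (H) and $N_0=1/\lambda_0$ in case (G). Put
$$r_j=\sqrt{\varepsilon/\eta}\;L^{-\tau j},\qquad N_j=N_0L^j,\qquad\gamma_j=r_jN_j,\qquad K=(\rho/\sqrt\varepsilon)^{1/(n-2)}.$$
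By the hypothesis $\rho\ge C\sqrt\varepsilon$, we may assume that $K$ is as large as we wish. Note that
$$H\text{ has type }(A,\varepsilon/r^2,r,N_0)\text{ at every point of }\bar B(p(0),\rho),\quad\text{if }r\le\rho/N_0.\tag{5}$$

Suppose that $|p(t)-p(0)|$ first reaches $\rho$ at a time $t_*>0$. Negative times are treated in the same way. We must prove
$$t_*\ge c\,\varepsilon^{-1/2}W(cK).\tag{6}$$

### Step 0. The orbit crosses two resonances of bounded order

Let $\omega^0(t)=\nabla h(p(t))$. Conservation of energy gives $|h(p(t))-h(p(0))|\le2\varepsilon$. Write $p(t)-p(0)=d\,v$ with $d>0$ and $|v|=1$. If $d^2\ge8A\varepsilon$, then convexity gives
$$v\cdot\omega^0(0)\le-\frac d{4A},\qquad v\cdot\omega^0(t)\ge\frac d{4A}.\tag{7}$$
After a signed permutation of the coordinates, we may assume that $\Omega:=\omega^0_n(0)=\max_i|\omega^0_i(0)|$. Applying (7) at $t_*$ gives $\Omega\ge\rho/(4A\sqrt n)$.

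Now fix $d=\rho/(16A^2\sqrt n)$. Let $I_0=[0,t_0]$, where $t_0$ is the first time at which $|p(t)-p(0)|=d$. On $I_0$ we have $|\omega^0(t)-\omega^0(0)|\le Ad\le\Omega/4$.

By (7), $v\cdot\omega^0/\omega_n^0$ varies by at least $d/(4A\Omega)$ on $I_0$. So some ratio $\omega_i^0/\omega_n^0$, $i<n$, varies by at least $d/(4A\sqrt n\,\Omega)$. Put
$$m_0=\lceil8A\sqrt n\,\Omega/d\rceil,\qquad \Gamma=\mathbb Z^{n-1}\times m_0^{-1}\mathbb Z\ \supset\ \mathbb Z^n.$$
Then $c/\rho\le m_0/\Omega\le C/\rho$.

The function $m_0\omega_i^0/\omega_n^0$ takes two distinct integer values $u$ on $I_0$. The two vectors $k=e_i-(u/m_0)e_n\in\Gamma$ are independent and have length at most $2$. For each of them, $k\cdot\omega^0$ vanishes somewhere in $I_0$.

Write $\Gamma_j=\{k\in\Gamma:0<|k|\le N_{j+1}\}$. This is a finite set.

### Step 1. Induction on scales

*Stage $j$* consists of a compact interval $I_j$, a Hamiltonian $h_j+f_j$, and an orbit $(p^j,q^j)$ of it defined on $I_j$. With $\omega^j(t)=\nabla h_j(p^j(t))$, we require:

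1. $h_j+f_j$ has type $((2-2^{-j})A,\ 2^{-j}\eta,\ r_j,N_j)$ at each $p^j(t)$.
2. If $j\ge1$, then $I_j\subset I_{j-1}$ and $|\omega^j-\omega^{j-1}|\le r_j$ on $I_j$.
3. $\operatorname{diam}p^j(I_j)\ge r_j$.
4. There are two independent $k\in\Gamma_j$, for each of which $k\cdot\omega^j$ vanishes somewhere in $I_j$.

By (5) and Step 0, the original orbit on $I_0$ is a stage $0$ when $K$ is large.

Call stage $j$ *doubly resonant* if there are $t\in I_j$ and independent $k_1,k_2\in\Gamma_j$ with
$$|k_1\cdot\omega^j(t)|\le4\gamma_j,\qquad|k_2\cdot\omega^j(t)|\le4\gamma_j.\tag{8}$$

**Claim.** *If stage $j$ is not doubly resonant, then there is a stage $j+1$.*

For $k\in\Gamma_j$, let $E_k=\{t\in I_j:|k\cdot\omega^j(t)|\le\gamma_j\}$. These sets are compact, and they are disjoint for independent vectors. By property 4, we can choose independent $k_1,k_2\in\Gamma_j$ and times $t_1\in E_{k_1}$, $t_2\in E_{k_2}$ for which $|t_1-t_2|$ is minimal. This minimum is positive. Let $I_{j+1}$ be the closed interval with endpoints $t_1,t_2$.

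The interior of $I_{j+1}$ meets no $E_k$. Otherwise minimality would fail, because $k$ is independent of $k_1$ or of $k_2$. Therefore
$$|k\cdot\omega^j|\ge\gamma_j\quad\text{on }I_{j+1},\quad\text{for all }k\in\Gamma_j.$$
Since $\Gamma\supset\mathbb Z^n$, Lemma 2 applies on $I_{j+1}$. It gives a Hamiltonian and an orbit with properties 1 and 2.

Change the signs of $k_1,k_2$ so that $k_1\cdot\omega^j$ and $k_2\cdot\omega^j$ are positive on $I_{j+1}$. Since (8) fails,
$$k_1\cdot\omega^j(t_1)=\gamma_j,\quad k_2\cdot\omega^j(t_1)>4\gamma_j,\qquad k_1\cdot\omega^j(t_2)>4\gamma_j,\quad k_2\cdot\omega^j(t_2)=\gamma_j .$$
Let $k$ be either of the independent vectors $k_1-k_2$ and $k_1-2k_2$. Then $k\cdot\omega^j(t_1)\le-2\gamma_j$ and $k\cdot\omega^j(t_2)\ge2\gamma_j$. Also $|k|\le3N_{j+1}\le N_{j+2}$ and $|k|\,r_{j+1}\le3L^{1-\tau}\gamma_j\le\gamma_j$. By property 2,
$$k\cdot\omega^{j+1}(t_1)\le-\gamma_j,\qquad k\cdot\omega^{j+1}(t_2)\ge\gamma_j .$$
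This proves property 4. It also gives
$$|\omega^{j+1}(t_2)-\omega^{j+1}(t_1)|\ge\frac{2\gamma_j}{3N_{j+1}}=\tfrac23L^{\tau-1}r_{j+1}>2A\,r_{j+1}.$$
The Hessian of $h_{j+1}$ is bounded by $2A$ on $B(p^{j+1}(t_1),r_{j+1})$. So $p^{j+1}(t_2)$ lies outside this ball. This proves property 3 and the claim.

By properties 1 and 3, at any stage $t_*\ge|I_j|\ge1/(\eta\gamma_j)$. Since $\gamma_j\to0$, the induction must stop. **Hence some stage $j$ is doubly resonant.**

### Step 2. A periodic frequency near the double resonance

Take $j,t,k_1,k_2$ as in (8), and put $\omega=\omega^j(t)$. By property 2,
$$|\omega-\omega^i(t)|\le2r_{i+1}\le\tfrac12c_1r_i\qquad(0\le i\le j).\tag{9}$$
In particular $\Omega/2\le\omega_n\le3\Omega/2$. So $T_0:=m_0/\omega_n$ satisfies $c/\rho\le T_0\le C/\rho$.

Write $T_0\omega=(X,m_0)$, and let $k_1',k_2'\in\mathbb Z^{n-1}$ consist of the first $n-1$ components of $k_1,k_2$. Put $N=N_{j+1}$ and $\beta=4\gamma_jT_0$. By (8) and the definition of $\Gamma$, both $k_1'\cdot X$ and $k_2'\cdot X$ are within $\beta$ of an integer. Moreover
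$$N\beta\le CN_j^2r_j/\rho\le CK^{2-n}L^{(2-\tau)j},$$
which is small because $\tau\ge2$.

The vectors $k_1',k_2'$ are independent. Otherwise $u_1k_1'+u_2k_2'=0$ for some integers $u_1,u_2$, not both zero and of modulus at most $N$. Then $T_0(u_1k_1+u_2k_2)\cdot\omega$ would be a nonzero integer of modulus at most $2N\beta<1$.

So Lemma 3 applies, with
$$\sigma\le CK^{-1}L^{-j\frac{\tau-2}{n-2}}.\tag{10}$$
Let $m$ be the integer it provides, and put $T=mT_0$. There is $\omega_*$ with $T\omega_*\in\mathbb Z^n$ and
$$|\omega-\omega_*|\le\sigma/T=\tfrac12c_1r,\qquad\text{where } r:=\frac{2\sigma}{c_1T}.\tag{11}$$
From $1\le m\le N\sigma/\beta$ we get $4r_j/L\le\sigma/T\le\sigma/T_0$. Hence
$$c\,r_j\le r\le C\rho/K.\tag{12}$$

### Step 3. Confinement at the matching scale

*Suppose that $r\ge r_0$.* By (9) and (11), $|\omega^0(t)-\omega_*|\le c_1r$. By (12), $r\le\min(d,\rho/N_0)$. By (10), $TrN_0\le C/K$.

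Apply Lemma 1 to the original Hamiltonian at $p(t)$, using (5) and $\varepsilon/r^2\le\eta$. Since $\operatorname{diam}p(I_0)\ge d\ge r$, the orbit leaves $B(p(t),r/4)$ within $I_0$. Hence
$$t_*\ge c\,\frac r\varepsilon\,W(cK)\ge c\,\varepsilon^{-1/2}W(cK).$$

*Suppose that $r<r_0$.* Let $i\le j$ be the largest index with $r_i\ge r$. Then $r_i\le Cr$. This follows from maximality if $i<j$, and from (12) if $i=j$.

By (9) and (11), $|\omega^i(t)-\omega_*|\le c_1r_i$. By (10), since $i\le j$ and $\tau\ge2$,
$$Tr_iN_i\le C\sigma L^i\le CK^{-1}L^{i\frac{n-\tau}{n-2}}.$$
Apply Lemma 1 to $h_i+f_i$ at $p^i(t)$. By property 3, the orbit $p^i$ leaves $B(p^i(t),r_i/4)$ within $I_i$. Hence
$$t_*\ge|I_i|\ge c\,\varepsilon^{-1/2}L^{i(\tau-1)}\,W\big(cKL^{-i\frac{n-\tau}{n-2}}\big)\ge c\,\varepsilon^{-1/2}W(cK),$$
where the last inequality is (3).

This proves (6), and with it Theorem 1. ∎

## 6. Proof of Theorem 2

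The notation of this section is independent of Sections 2–5. If $q(t)$ solves $\ddot q=-\nabla V(q)$, then $q(\sqrt\varepsilon\,t)$ solves the equation with potential $\varepsilon V$. Taking $R$ to be a constant multiple of $\rho/\sqrt\varepsilon$, it is therefore enough to prove the following.

> For every large $R$ there are a smooth $V$ with $\|V\|_{C^\ell}\le C$ and a solution of $\ddot q=-\nabla V(q)$ whose velocity changes by at least $cR$ within time $CR^{2+\ell/(n-2)}\log R$.

A pendulum near its separatrix will steer the particle repeatedly through a weak prism. This is a version of Arnold's mechanism [Ar]. The use of small bumps that the orbit usually misses follows Herman's idea in [MS]. See also [KL] for examples built from localized potentials.

### Gates

Write $q=(x,\theta,\phi)\in\mathbb T\times\mathbb T\times\mathbb T^{n-2}$. There is a unit vector $\nu\in\mathbb R^{n-2}$ such that, for all small $\delta$:

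**(a)** distinct points of $\mathbb Z^{n-2}$ within $2\delta$ of $\mathbb R\nu$ have $\nu$-components at least $c\delta^{3-n}$ apart;

**(b)** every interval of length $C\delta^{3-n}$ contains a number $m\cdot\nu$ with $m\in\mathbb Z^{n-2}$ and $\operatorname{dist}(m,\mathbb R\nu)\le\delta/2$.

We call the numbers in (b) *gates*.

For $n=3$, take $\nu=1$. For $n\ge4$, take a badly approximable direction [Sc], so that $|m|\operatorname{dist}(m,\mathbb R\nu)^{n-3}\ge c$ for all integer vectors $m\ne0$. This gives (a). To get (b), dilate $\nu^\perp$ by $\delta^{-1}$ and $\nu$ by $\delta^{n-3}$. The image of $\mathbb Z^{n-2}$ is unimodular, and its shortest vector is bounded below. By Minkowski's second theorem its covering radius is bounded. Applying this with a small constant multiple of $\delta$ gives (b).

Put $\delta=100\lambda R^{-1/(n-2)}$, so that $\delta^{3-n}=(100\lambda)^{2-n}R\delta$. Fix the constant $\lambda\le1/100$ so small that the separation in (a) is at least $100R\delta$. Note that $R\delta\ge100\lambda$, and that the gaps between gates are $O(R)$. Put
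$$\mu=\delta^\ell,\qquad\zeta=\mu/R^2,\qquad\kappa=\zeta^3 .$$

### The potential

Near $\phi=0$, write $\phi=s\nu+\phi^\perp$. For $j=0,1$, let $\xi_j=x-10j\delta$ and $\theta_j=\theta-j/2$, both taken modulo $1$ in $[-\frac12,\frac12)$. Let $\chi_j(x,\theta,\phi^\perp)$ be a smooth cutoff, with derivatives of order $m$ of size $O(\delta^{-m})$, such that:

- $\chi_j=1$ on the *core* $|\xi_j|\le2\delta$, $|\theta_j|\le0.4$, $|\phi^\perp|\le\delta$;
- $\chi_j$ is supported in $|\xi_j|\le3\delta$, $|\theta_j|\le0.45$, $|\phi^\perp|\le2\delta$.

Let $\beta$ be a smooth nondecreasing function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$V=-\tfrac12\cos^2\pi x+V_0+V_1,$$
$$V_j=\chi_j\cdot\Big(\mu\big[\beta(s/\lambda)-\beta(s/\lambda-3+\theta_j)\big]+\kappa\,\xi_j^2\,\beta'(s/\lambda)\Big).$$
The functions $V_0,V_1$ vanish unless $0\le s\le5\lambda$. They extend by zero to the torus and have disjoint supports. Since $\mu=\delta^\ell$, we have $\|V\|_{C^\ell}\le C$.

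Let $e=\frac12\dot x^2-\frac12\cos^2\pi x$ be the energy of the pendulum. Consider the one-parameter family of initial data
$$x(0)\in J_0=[-\delta,\delta],\quad e=0,\quad\dot x>0,\quad\theta=\dot\theta=0,\quad\phi=0,\quad\dot\phi=R\nu .$$
The total energy is $R^2/2$. We lift orbits to $\mathbb R^n$. As long as an orbit meets the supports of the $V_j$ only in the cores, we have $\phi(t)=\sigma(t)\nu$ for a real function $\sigma$. Define $\psi$ by $\tan\psi=\dot\theta/\dot\sigma$.

### Crossing one gate

Suppose that $\sigma$ reaches a gate $\sigma_*$, and that at this moment, for some $j$,
$$|\xi_j|\le\delta,\quad|\theta_j|\le0.3,\quad\dot x>0,\quad0\le e\le\kappa^2,\quad0\le\psi\le\tfrac1{10}.\tag{13}$$
The passage to $\sigma_*+5\lambda$ takes time at most $6\lambda/R\le0.06\,\delta$, and $\dot x=1+o(1)$ as $R\to\infty$. So $x$ moves by at most $\delta/10$ and $\theta$ by at most $\lambda$. The orbit therefore stays in the core. We mark outgoing values by $+$.

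In the core, $\dot e=-2\kappa\xi_j\beta'(s/\lambda)\dot x$. If the incoming value of $\xi_j$ is $\pm\delta$, then $e$ changes by at least $c\kappa\delta/R\gg\kappa^2$ in modulus. Hence
$$|e^+|\le\kappa,\qquad e^+>\kappa^2\ \text{ if }\xi_j=-\delta,\qquad e^+<0\ \text{ if }\xi_j=\delta .\tag{14}$$

To describe the motion of $(\sigma,\theta)$, first omit the $\kappa$-term and take the incoming speed to be exactly $R$. In the time $Rt$, this is a unit-speed particle in $\zeta$ times a fixed potential. It crosses two disjoint flat layers, whose normals make angles $0$ and $\psi_*=\arctan\lambda$ with the $\sigma$-axis.

Conservation of energy and of tangential momentum gives Snell's laws. If $\psi'$ is the direction between the layers, then
$$\sin\psi=\sqrt{1-2\zeta}\,\sin\psi',\qquad\sin(\psi^+-\psi_*)=\sqrt{1-2\zeta}\,\sin(\psi'-\psi_*).$$
So the deflection is *independent of $\theta$*, and it equals $\zeta(\tan\psi-\tan(\psi-\psi_*))+O(\zeta^2)$.

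In the same time variable, the true force and incoming speed differ from those of this model by $O(\kappa)$. Smooth dependence on parameters and Gronwall's inequality give
$$\psi^+=\psi+\zeta G(\psi)+O(\kappa),\qquad\theta^+=\theta+5\lambda\tan\psi+\zeta G_1(\theta_j,\psi)+O(\kappa).\tag{15}$$
Here $G$ and $G_1$ are bounded in $C^1$ uniformly in $R$, and $G\ge c$. In particular $c\zeta\le\psi^+-\psi\le C_*\zeta$ for a constant $C_*$. Put $i_*=\lfloor1/(10C_*\zeta)\rfloor$.

### Steering

Using (b), choose gates $0=\sigma_0<\sigma_1<\cdots$ with
$$\sigma_{i+1}-\sigma_i=\tfrac3\pi R\log(1/\kappa)+O(R).$$
We construct compact intervals $J_0\supset J_1\supset\dots\supset J_{i_*}$ and indices $j_i\in\{0,1\}$. For initial data in $J_i$ we require:

- Before reaching $\sigma_i$, the orbit meets the supports of $V_0,V_1$ only when crossing the gates $\sigma_0,\dots,\sigma_{i-1}$, inside the cores $j_0,\dots,j_{i-1}$.
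- At $\sigma_i$, condition (13) holds with $j=j_i$.
- The value of $x-i-10j_i\delta$ at $\sigma_i$ maps $J_i$ onto $[-\delta,\delta]$.

This holds for $i=0$, with $j_0=0$. Suppose it holds for some $i<i_*$. After the gate $\sigma_i$ we have $0\le\psi^+\le(i+1)C_*\zeta\le1/10$. Continue each orbit *freely*, that is, ignoring $V_0+V_1$, until $\sigma=\sigma_{i+1}$. The flight time lies between $\frac{2.9}\pi\log\frac1\kappa$ and $\frac{3.1}\pi\log\frac1\kappa$.

*Choice of $j_{i+1}$.* Let $\Delta\psi_{i+1}$ and $\Delta\theta_{i+1}$ be the oscillations over $J_i$ of $\psi$ and $\theta$ on arrival at $\sigma_{i+1}$. Put $\Delta\psi_0=\Delta\theta_0=0$. By (15),
$$\Delta\psi_{i+1}\le(1+C\zeta)\Delta\psi_i+C\kappa,$$
$$\Delta\theta_{i+1}\le(1+C\zeta)\Delta\theta_i+CR\log R\,(\Delta\psi_i+\kappa).$$
The same inequalities hold at the earlier steps, and $i\le C/\zeta$. Hence
$$\Delta\theta_{i+1}\le C\kappa\zeta^{-2}R\log R=C\zeta R\log R<\tfrac1{20}.$$
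Every real number is within $1/4$ of $0$ or of $1/2$ modulo $1$. So there is $j_{i+1}$ such that $|\theta_{j_{i+1}}|\le0.3$ on arrival, for all data in $J_i$.

*Choice of $J_{i+1}$.* By (14), $e^+$ maps some compact subinterval of $J_i$ onto $[0,\kappa^2]$. When $e^+=0$, the pendulum never passes $x=i+\frac12$. When $e^+=\kappa^2$, it passes $x=i+\frac54$ before arrival, because
$$\int_0^{5/4}\frac{dx}{\sqrt{2\kappa^2+\cos^2\pi x}}=\frac2\pi\log\frac1\kappa+O(1).$$
By continuity, there is a further compact subinterval $J_{i+1}$ that the arrival value of $x$ maps onto $i+1+10j_{i+1}\delta+[-\delta,\delta]$.

*The free flight is the true motion.* For data in $J_{i+1}$, the coordinate $x$ increases during the flight. It can lie in $[-3\delta,13\delta]+\mathbb Z$ only during the first and the last $20\delta$ units of time. During those times, $\sigma$ is within $25R\delta$ of $\sigma_i$ or of $\sigma_{i+1}$.

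By (a), every other interval of $\sigma$ on which $\sigma\nu$ can meet the support starts at least $100R\delta$ away from these two gates. Its length is $5\lambda\le R\delta$. So the flight avoids the supports of $V_0$ and $V_1$. This completes the induction.

### Conclusion

Take an initial datum in $J_{i_*}$. After $i_*$ gates we have $\psi\ge c\,\zeta\,i_*\ge c$. So $\dot\theta$ has increased from $0$ to at least $cR$. The elapsed time is at most
$$C\,i_*\log(1/\kappa)\le CR^2\delta^{-\ell}\log R\le CR^{2+\ell/(n-2)}\log R .$$
This proves Theorem 2. ∎
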